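\documentclass[a4paper,11pt]{article}
\usepackage[a4paper, total={6.4in, 9.5in}]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\numberwithin{equation}{section}

\title{On the small data problem for critical wave maps into manifolds of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that wave maps from $\R^{1+2}$ and $\R^{1+3}$ into an arbitrary complete Riemannian manifold of bounded geometry are globally smooth if their initial data are smooth, constant near infinity and small in the critical Sobolev norm. In two space dimensions, this means that the energy is small. The threshold depends only on the dimensions and on bounds for the injectivity radius, the curvature and finitely many of its derivatives. Earlier results in these dimensions require a special target or a uniform isometric embedding into a Euclidean space, which exists only if the volume growth is polynomial. We replace this embedding by a family of bounded immersions, each of which is made totally geodesic, and estimate all bounded smooth functions of the solution simultaneously. We also prove weak Lipschitz stability and continuous dependence on the data.
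\end{abstract}

\section*{Introduction}
A map $u:\R^{1+n}\to\M$ into a Riemannian manifold is a wave map if $\nabla^\alpha\partial_\alpha u=0$. This equation is invariant under dilations, and so is the norm of the initial data in $\dot H^{n/2}\times\dot H^{n/2-1}$. For $n=2$, the square of this norm is the energy. A central question of the theory is whether smooth data which are small in this norm lead to global smooth solutions, see the survey \cite{Ta04}. The critical norm does not control the oscillation of a map. Arbitrarily small data can therefore visit an arbitrarily large part of $\M$, so that some uniformity of the target has to be assumed. The natural assumption is that $\M$ has bounded geometry. The following results are known.
\begin{enumerate}
\item[1.] For data which are small in the stronger Besov norm $\dot B^{n/2}_{2,1}$, the solution stays in one chart and is global, see \cite{Ta01}.
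\item[2.] In high dimensions, the question was answered by Tao \cite{Tao01a} for spheres and by Klainerman and Rodnianski \cite{KR01} for boundedly parallelizable targets, in both cases for $n\ge5$. Shatah and Struwe \cite{SS02} and Nahmod, Stefanov and Uhlenbeck \cite{NSU03} treated general classes of targets for $n\geq4$. These proofs rest on Strichartz estimates which fail for $n=2,3$.
\item[3.] For $n=2,3$, there are two groups of results.
\begin{itemize}
\item[a)] Tao \cite{Tao01b} treated spheres. Krieger treated certain surfaces for $n=3$ and the hyperbolic plane for $n=2$, see \cite{Kr03,Kr04}.
\item[b)] Tataru \cite{Ta05} proved global well-posedness for all targets with a uniform isometric embedding into a Euclidean space. This includes closed manifolds and, by projection, their coverings.
\end{itemize}
\end{enumerate}
The hypothesis in 3b) is much stronger than bounded geometry. Petrunin \cite{Pe24} showed that a manifold of bounded geometry embeds isometrically into a Euclidean space with a uniformly thick tubular neighbourhood if and only if it has uniformly polynomial volume growth. To our knowledge, the question has thus remained open in dimensions two and three for general targets of bounded geometry, for instance for a generic perturbation of hyperbolic $3$-space. We answer it affirmatively in Theorem \ref{thm_regularity}, and we prove the corresponding stability statements in Theorem \ref{thm_stability}.

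\subsubsection*{Our approach}
Every manifold of bounded geometry has an immersion $\Phi$ into a bounded subset of some $\R^L$ with uniform bounds on all derivatives. It is in general neither injective nor isometric. We change the ambient metric along $\M$ so that $\Phi$ becomes isometric and totally geodesic. Then $\phi=\Phi(u)$ solves
\begin{equation*}
\Box\phi+\Gamma(u)(\partial^\alpha\phi)\,\partial_\alpha\phi=0,
\end{equation*}
where $\Gamma$ is a metric connection on all of $\R^L$ and not just on the tangent spaces of $\M$. This system can be renormalized without reference to a constraint.

The difficulty is that $\Gamma(u)$ is not a function of $\phi$. Infinitely many sheets of $\M$, with unrelated geometries, may pass through the same ball in $\R^L$. An estimate for $\phi$ therefore says nothing about the coefficients. Since $\Phi$ need not be isometric, we may append any bounded smooth function $F$ to it as a further coordinate, and this yields an equation for $F(u)$. However, its coefficients contain two derivatives of $F$, so that a bootstrap argument over the unit ball of $C^K(\M)$ would not close.

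We instead run the bootstrap argument over a family $\F$ which consists of the components of one immersion and of bounded combinations of fixed cut-off functions. This family is bounded in every $C^j(\M)$, so the loss of derivatives does no harm. On the other hand, a Fourier expansion in each chart writes every function in $C^K(\M)$ as a series in members of $\F$ and their exponentials. The Moser estimate for the sine and cosine then controls all coefficients.

\subsubsection*{Related work}
Making the target totally geodesic in order to remove the constraint is a device of Hamilton \cite{Ham75}. For wave maps into compact targets, totally geodesic embeddings into parallelizable manifolds appear in \cite{CT93,KR01}. We use the function spaces and multilinear estimates of Tataru and Tao \cite{Ta01,Tao01b} and the Moser estimate of Tataru \cite{Ta05} without proof. Frequency envelopes and the gauge in Section \ref{sec_gauge} are due to Tao \cite{Tao01a,Tao01b}, and the gauge was adapted to embedded targets in \cite{Ta05}. We give its construction in full because our coefficients are of a different kind. Large data results for $n=2$ are known for closed targets \cite{ST10a,ST10b} and for hyperbolic targets \cite{KrS12,Tao08}. We do not consider large data here.

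\subsubsection*{Outline of the paper}
Section \ref{sec_notation} contains the notation and the results which we quote. In Section \ref{sec_extension}, we state the problem, construct the immersions and estimate functions of a map. The renormalization and the two theorems follow in Section \ref{sec_analysis}. The dyadic summations and a continuity lemma are proved in the Appendix.

\section{Notation and Preliminaries}
\label{sec_notation}
Throughout, $n\in\{2,3\}$ and $\M$ is a complete connected $m$-dimensional Riemannian manifold of \emph{bounded geometry}. This means that its injectivity radius is at least $r_0>0$ and that $|\nabla^j\mathrm{Rm}|\le C_j$ for all $j\geq 0$. We set $\|H\|_{C^j}=\sum_{i\le j}\sup_\M|\nabla^iH|$. A function or tensor on $\M$ is \emph{uniformly smooth} if each of its $C^j$-norms is bounded in terms of $j$, $m$, $r_0$ and finitely many of the $C_i$. Implicit constants in $\lesssim$ depend only on $n$, $m$, $r_0$ and finitely many of the $C_i$.

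Greek indices $\alpha$ are raised with the Minkowski metric and summed. We write
$$
\Box=\partial^\alpha\partial_\alpha,\qquad Q(f,g)=\partial^\alpha f\,\partial_\alpha g,\qquad f[t]=(f(t),\partial_tf(t)),
$$
and $\HH^s=\dot H^{n/2+s}\times\dot H^{n/2-1+s}$, $\HH=\HH^0$. Functions on $I\times\R^n$ are smooth and differ from a constant by a Schwartz function of $x$, unless stated otherwise. Frequency always means spatial frequency. The Littlewood--Paley projection $P_{<k}$ has a symbol which equals one for $|\xi|\le2^{k-1}$ and vanishes for $|\xi|\ge2^k$. We set $P_k=P_{<k+1}-P_{<k}$, $f_k=P_kf$, $f_{<k}=P_{<k}f$ and $f_{\ge k}=f-f_{<k}$. Given $\sigma>0$, an \emph{envelope} is a positive sequence $(c_k)_{k\in\mathbb Z}$ with $c_j\le2^{\sigma|j-k|}c_k$ for all $j,k$.

\begin{prop}[Function spaces]
\label{prop_spaces}
There are constants $0<10\sigma<\delta<1$ and $K_0\in\mathbb N$ and translation invariant normed spaces $S$ and $N$ of functions on $\R^{1+n}$ with the following properties. They also hold, uniformly in $T$, for the spaces $S[I]$ and $N[I]$ of restrictions to $I=[0,T]$.
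\begin{enumerate}
\item[(i)] $\|f\|_S^2\sim\|f\|_{L^\infty}^2+\sum_k\|f_k\|_S^2$ and $\|R\|_N^2\sim\sum_k\|R_k\|_N^2$.
\item[(ii)] $\|R\|_N\lesssim\|R\|_{L^1_t\dot H^{n/2-1}}$ and
\begin{equation}
\sup_t\|f_k[t]\|_\HH\lesssim\|f_k\|_S\lesssim\|f_k[0]\|_\HH+\|\Box f_k\|_N.\label{energy}
\end{equation}
\item[(iii)] With $k_*$ denoting the largest of the $k_i$,
\begin{align}
\|f_{<k+O(1)}g_k\|_S&\lesssim\|f\|_S\|g_k\|_S,\label{SS1}\\
\|P_k(f_{k_1}g_{k_2})\|_S&\lesssim2^{-\delta(k_*-k)}\|f_{k_1}\|_S\|g_{k_2}\|_S,\label{SS2}\\
\|P_k(f_{<k+O(1)}R_k)\|_N&\lesssim\|f\|_S\|R_k\|_N,\label{SN1}\\
\|P_k(f_{k_1}R_{k_2})\|_N&\lesssim2^{-\delta(k-k_2)_+}\|f_{k_1}\|_S\|R_{k_2}\|_N,\label{SN2}\\
\|P_kQ(f_{k_1},g_{k_2})\|_N&\lesssim2^{-\delta(k_*-k)}\|f_{k_1}\|_S\|g_{k_2}\|_S,\label{bi}\\
\|P_k(f_{k_1}Q(g_{k_2},h_{k_3}))\|_N&\lesssim2^{-\delta(k_*-k)}2^{-\delta(k_1-\min\{k_2,k_3\})_+}\|f_{k_1}\|_S\|g_{k_2}\|_S\|h_{k_3}\|_S.\label{tri}
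\end{align}
\item[(iv)] If $f$ is real, $c$ is an envelope and $\|f_k\|_S\le c_k$ for all $k$, then
\begin{equation}
\|P_ke^{\ii f}\|_S\lesssim(1+\|f\|_S)^{K_0}c_k.\label{moser}
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
See \cite{Tao01b}, Theorem 3, and, for the Moser estimate (iv), \cite{Ta05}. Both papers treat all $n\ge2$. The estimates are collected in the present form, in the notation of $n=2$, in \cite{ST10a}, Proposition 2.3.
\end{proof}
By translation invariance, these estimates remain true for averages, with respect to finite measures, of products of spatial translates. In particular, Littlewood--Paley projections may be inserted anywhere, and $\|\nabla_xf_j\|_S\lesssim2^j\|f_j\|_S$. By (i), they also apply to any function whose frequency is comparable to $2^k$.

Let $d$ be a summable envelope with $\eta:=\|d\|_{\ell^2}\le1$. We set
$$
[f]=\|f\|_{L^\infty}+\sup_kd_k^{-1}\|f_k\|_S,\qquad\{f\}=\sup_k2^{-\sigma k}\|f_k\|_S,
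$$
where $\{f\}$ is used only if $f$ vanishes at spatial infinity. We then have $\|f_{<k}\|_S\lesssim2^{\sigma k}\{f\}$. By (i) and Lemma \ref{lem_para} in the Appendix,
\begin{equation}
\|f\|_S\lesssim\|f\|_{L^\infty}+\eta[f],\qquad[fg]\lesssim[f][g],\qquad\{fg\}\lesssim\{f\}[g].\label{algebra}
\end{equation}

\section{The unconstrained wave map equation}
\label{sec_extension}
\subsection{Wave maps and critical norms}
\begin{defn}
A smooth map $u:I\times\R^n\to\M$ is called classical if there are $p\in\M$ and $R>0$ with $u(t,x)=p$ for $|x|\ge R+|t|$. It is a wave map if
\begin{equation}
\Box H(u)=\nabla^2H(\partial^\alpha u,\partial_\alpha u)\qquad\text{for all }H\in C^\infty(\M).\label{wm}
\end{equation}
Classical data are smooth maps $u[0]:\R^n\to T\M$ which equal $(p,0)$ outside a compact set.
\end{defn}
Every compact subset of $\M$ has a neighbourhood which is isometric to an open subset of a closed manifold. To see this, one doubles a larger compact domain. Hence the following result gives local existence and uniqueness for the target $\M$ as well.

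\begin{prop}
\label{prop_local}
Let the target be a closed submanifold of a Euclidean space. Then classical data have a unique local classical solution. If $s>0$ and $u[t]-(p,0)$ is bounded in $H^{n/2+s}\times H^{n/2-1+s}$ on a finite interval $[0,T)$, then this solution extends classically beyond $T$.
\end{prop}
\begin{proof}
See \cite{KM95,KS97,KS02}, and compare \cite{Tao01b}, Section 2.
\end{proof}

We fix $K=K_0+m+3$ and let $\mathcal B$ be the set of smooth $H:\M\to\R$ with $\|H\|_{C^K}\le1$. Sizes and distances of data are measured by
\begin{align*}
\|u[t]\|_s&=\sup_{H\in\mathcal B}\|H(u)[t]\|_{\HH^s},\\
\rho_0(u[t],v[t])&=\sup_{H\in\mathcal B}\|(H(u)-H(v))[t]\|_\HH,\\
\rho_w(u[t],v[t])&=\sup_{H\in\mathcal B}\,\sup_k\,2^{-\sigma k}\|P_k(H(u)-H(v))[t]\|_\HH.
\end{align*}
The weak distance $\rho_w$ has $\sigma$ derivatives less than the critical norm. We use it for maps with the same value $p$ at infinity.

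\begin{remark}
For $n=2$ we have $\|u[0]\|_0^2\le\int|\partial_tu|^2+|\nabla_xu|^2\,dx$. For a closed target in $\R^L$, the proof of Lemma \ref{lem_data} below shows that smallness of $\|u[0]\|_0$ is equivalent to smallness of the usual $\HH$-norm.
\end{remark}

\begin{problem}
\label{problem_regularity}
Show that classical data for which $\|u[0]\|_0$ is small have a global classical solution.
\end{problem}
\begin{problem}
\label{problem_stability}
Show that this solution depends continuously on the data, uniformly in time.
\end{problem}

\subsection{Construction of totally geodesic immersions}
Choose $r>0$ with $5r<r_0$ such that the metric and its inverse have uniformly bounded derivatives of all orders in normal coordinates on balls of radius $4r$, see \cite{Ei91}. Let $\{p_\lambda\}_{\lambda\in\Lambda}$ be a maximal $r$-separated set. The balls $B(p_\lambda,r)$ cover $\M$. By volume comparison, the number of points $p_{\lambda'}$ within distance $8r$ of $p_\lambda$ is uniformly bounded. We can therefore split $\Lambda$ into $J\lesssim1$ classes $\Lambda_\nu$ such that the balls $B(p_\lambda,4r)$, $\lambda\in\Lambda_\nu$, are disjoint.

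Let $x_\lambda:B(p_\lambda,4r)\to\{|x|<4\}\subset\R^m$ be normal coordinates divided by $r$. For $j=1,2,3$, let $\zeta_j\ge0$ be smooth, equal to one on $\{|x|\le j\}$ and compactly supported in $\{|x|<j+1\}$. For bounded sequences $a=(a_\lambda)$, we define
$$
y_\nu=\sum_{\lambda\in\Lambda_\nu}\zeta_3(x_\lambda)\,x_\lambda,\qquad Y=(y_1,\dots,y_J):\M\to\R^{mJ},\qquad\chi_a=\sum_{\lambda\in\Lambda}a_\lambda\,\zeta_2(x_\lambda).
$$
Since $y_\nu=x_\lambda$ on $B(p_\lambda,3r)$ for $\lambda\in\Lambda_\nu$, we have $|dY(X)|\gtrsim|X|$ for all $X\in T\M$.

\begin{defn}
The family $\F$ consists of the components of $Y$ and of all $\chi_a$ with $a$ real and $\|a\|_{\ell^\infty}\le1$.
\end{defn}
All members of $\F$ are uniformly smooth. In particular, $\F\subset C\mathcal B$ for some $C\lesssim1$.

\begin{lem}
\label{lem_fourier}
Every smooth $H$ with $\|H\|_{C^K}<\infty$ has an expansion
$$
H=\sum_{\nu=1}^J\sum_{\xi\in\mathbb Z^m}\chi_{a(\nu,\xi)}\,e^{\ii\xi\cdot y_\nu},\qquad\|a(\nu,\xi)\|_{\ell^\infty}\lesssim(1+|\xi|)^{-K}\|H\|_{C^K},
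$$
with complex sequences $a(\nu,\xi)$. The series converges in $C^\infty_{loc}(\M)$.
\end{lem}
\begin{proof}
The functions $\theta_\lambda=\zeta_1(x_\lambda)/\sum_{\lambda'}\zeta_1(x_{\lambda'})$ form a uniformly smooth partition of unity. The function $(\theta_\lambda H)\circ x_\lambda^{-1}$ is supported in $\{|x|<2\}$. Its Fourier coefficients $h_\lambda(\xi)$ on $(-\pi,\pi)^m$ are bounded by $C(1+|\xi|)^{-K}\|H\|_{C^K}$. Let $\lambda\in\Lambda_\nu$. On the support of $\zeta_2(x_\lambda)$ we have $y_\nu=x_\lambda\in(-\pi,\pi)^m$, and $\zeta_2(x_\lambda)=1$ on the support of $\theta_\lambda$. Hence
$$
\theta_\lambda H=\zeta_2(x_\lambda)\sum_\xi h_\lambda(\xi)e^{\ii\xi\cdot y_\nu}\qquad\text{on all of }\M.
$$
We set $a(\nu,\xi)_\lambda=h_\lambda(\xi)$ for $\lambda\in\Lambda_\nu$ and $a(\nu,\xi)_\lambda=0$ otherwise, and sum over $\lambda$.
\end{proof}

For $F\in\F$, we consider the immersion $\Phi=(Y,F):\M\to\R^L$, where $L=mJ+1$.

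\begin{lem}
\label{lem_connection}
There are $L\times L$ matrices $E$, $\Gamma(z)$ and $\Omega(z)$ on $\M$, the last two depending linearly on $z\in\R^L$, such that $E$, $E^{-1}$, $\Gamma$ and $\Omega$ are uniformly smooth, uniformly in $F\in\F$, and such that
\begin{align}
&\Gamma(z)z'=\Gamma(z')z,\qquad\Omega(z)^T=-\Omega(z),\label{sym}\\
&\nabla^2\Phi(X,X')=-\Gamma(d\Phi X)\,d\Phi X',\label{tg}\\
&\partial_XE=E\,\Gamma(d\Phi X)-\Omega(d\Phi X)\,E\label{metric}
\end{align}
for all $z,z'\in\R^L$ and all tangent vectors $X,X'$ at a point of $\M$.
\end{lem}
\begin{proof}
Let $\pi=(d\Phi^*d\Phi)^{-1}d\Phi^*:\R^L\to T\M$. Then $\Pi=I-d\Phi\,\pi$ is the Euclidean projection onto the normal space. On the trivial bundle $\M\times\R^L$, we define a metric and a connection by
$$
G=\pi^*\pi+\Pi,\qquad D_XZ=d\Phi\,\nabla_X(\pi Z)+\Pi\,\partial_X(\Pi Z)=:\partial_XZ+A(X)Z.
$$
This is the direct sum of the Levi-Civita connection and the normal connection, so that $\partial_XG=GA(X)+A(X)^TG$. For $Z=d\Phi X'$, we have $D_XZ=d\Phi\nabla_XX'$, and hence $A(X)\,d\Phi X'=-\nabla^2\Phi(X,X')$. We set
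$$
\Gamma(z)z'=A(\pi z)z'+A(\pi z')\Pi z=A(\pi z)\Pi z'+A(\pi z')\Pi z-\nabla^2\Phi(\pi z,\pi z').
$$
The second expression is symmetric. The first one gives $\Gamma(d\Phi X)=A(X)$, and (\ref{tg}) follows. Finally, let $E=G^{1/2}$ and $\omega(X)=(EA(X)-\partial_XE)E^{-1}$. Then
$$
E(\omega+\omega^T)E=GA+A^TG-\partial G=0,
$$
so that $\Omega(z)=\omega(\pi z)$ is antisymmetric and satisfies (\ref{metric}). All these objects are uniformly smooth because $\Phi$ is uniformly smooth and $|d\Phi X|\gtrsim|X|$.
\end{proof}

\begin{remark}
The matrices $\Gamma$ are the Christoffel symbols, along $\M$, of a metric on the normal bundle for which the reflection $Z\mapsto-Z$ is an isometry. Identity (\ref{tg}) says that the zero section is totally geodesic. Only these values along $\M$ are needed, so different sheets of $\Phi(\M)$ do not interfere.
\end{remark}

Let $u$ be a wave map and $\phi=\Phi(u)$. From now on, we write $E$, $\Gamma$ and $\Omega$ for the compositions of these matrices with $u$. Since $\partial_\alpha u=\pi\,\partial_\alpha\phi$, we obtain from (\ref{wm}), (\ref{tg}) and (\ref{metric}) that
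\begin{align}
\Box\phi&=-\Gamma(\partial^\alpha\phi)\,\partial_\alpha\phi,\label{eq_phi}\\
\partial_\alpha E&=E\,\Gamma(\partial_\alpha\phi)-\Omega(\partial_\alpha\phi)\,E,\label{eq_E}\\
\Box H(u)&=\sum_{b,c=1}^LH_{bc}(u)\,Q(\phi^b,\phi^c).\label{eq_H}
\end{align}
Here $H_{bc}=\nabla^2H(\pi e_b,\pi e_c)$ is uniformly smooth whenever $H$ is.

\subsection{Estimates for functions of a map}
To nonconstant classical data, we associate the envelope
\begin{equation}
c_k=\sum_j2^{-\sigma|j-k|}\|P_jY(u)[0]\|_\HH.\label{envelope}
\end{equation}
By Young's inequality,
\begin{equation}
\|2^{sk}c_k\|_{\ell^2}\lesssim\|u[0]\|_s\qquad\text{for }|s|\le\sigma/2.\label{young}
\end{equation}
Since the data are smooth and constant outside a compact set, $2^{\sigma|k|}c_k$ is bounded from above and below by positive constants depending on the data. In particular, $c$ is summable. This single envelope controls all functions of the data.

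\begin{lem}
\label{lem_data}
If $\|u[0]\|_0\le1$, then $\|P_kH(u)[0]\|_\HH\lesssim\|H\|_{C^2}\,c_k$.
\end{lem}
\begin{proof}
Let $\|H\|_{C^2}\le1$ and $t=0$. The derivative $\partial_\alpha H(u)$ is a sum of products $fz$. Here $z$ is a component of $\partial_\alpha Y(u)$, and $f$ is the composition of $u$ with a function of bounded $C^1$-norm. As $\dot H^{n/2-1}\subset L^n$, we have $\|f\|_{L^\infty}+\|\nabla_xf\|_{L^n}\lesssim1$, and so $\|f_i\|_{L^n}\lesssim2^{-i}$. We claim that
$$
\|P_k(fz_j)\|_{L^2}\lesssim2^{-|j-k|}\|z_j\|_{L^2}.
$$
This is clear for $|j-k|\le5$. For $j<k-5$, only the $f_i$ with $|i-k|\le3$ contribute, and Bernstein's inequality gives $\|z_j\|_{L^q}\lesssim2^j\|z_j\|_{L^2}$ for $\frac1q=\frac12-\frac1n$. For $j>k+5$, only the $f_i$ with $|i-j|\le3$ contribute, and $P_k$ maps $L^q$ to $L^2$ with norm $O(2^k)$ for $\frac1q=\frac12+\frac1n$. In both cases, the claim follows from H\"older's inequality. Since $0\le\frac n2-1\le\frac12$, we conclude that
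$$
\|P_k(fz)\|_{\dot H^{n/2-1}}\lesssim\sum_j2^{-|j-k|/2}\|z_j\|_{\dot H^{n/2-1}}\lesssim c_k.\qedhere
$$
\end{proof}

\begin{defn}
Let $d$ be a summable envelope with $\eta=\|d\|_{\ell^2}\le1$. A classical map $u$ on $I\times\R^n$ is controlled by $d$ if $\|P_kF(u)\|_{S[I]}\le d_k$ for all $F\in\F$ and $k\in\mathbb Z$.
\end{defn}

The next lemma recovers the derivatives which are lost in passing from $\Phi$ to $\Gamma$.

\begin{lem}
\label{lem_composition}
If $u$ is controlled by $d$, then $[H(u)]\lesssim\|H\|_{C^K}$ for all smooth $H$. If $v$ is also controlled by $d$ and has the same value at infinity, then
$$
\{H(u)-H(v)\}\lesssim\|H\|_{C^K}\,\mu,\qquad\mu:=\sup_{F\in\F}\{F(u)-F(v)\}.
$$
\end{lem}
\begin{proof}
We have $[F(u)]\lesssim1$ for $F\in\F$. Splitting $a$ into real and imaginary parts gives $[\chi_a(u)]\lesssim\|a\|_{\ell^\infty}$. Let $f=\xi\cdot y_\nu(u)$. Then $\|f\|_S\lesssim|\xi|$ and $\|f_k\|_S\lesssim|\xi|d_k$, so that (\ref{moser}) yields $[e^{\ii f}]\lesssim(1+|\xi|)^{K_0+1}$. The first claim now follows from Lemma \ref{lem_fourier} and (\ref{algebra}), since $K>K_0+1+m$.

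With $g=\xi\cdot y_\nu(v)$, we have
$$
\chi_a(u)e^{\ii f}-\chi_a(v)e^{\ii g}=(\chi_a(u)-\chi_a(v))e^{\ii f}+\ii(f-g)\,\chi_a(v)\int_0^1e^{\ii(g+\vartheta(f-g))}\,d\vartheta.
$$
By (\ref{moser}) and (\ref{algebra}), the norm $\{\cdot\}$ of this expression is at most $C\|a\|_{\ell^\infty}(1+|\xi|)^{K_0+2}\mu$. We can sum again, since $K>K_0+2+m$.
\end{proof}

\section{The small data problem}
\label{sec_analysis}
\subsection{Renormalization}
\label{sec_gauge}
In this subsection, $u$ is a classical wave map on $[0,T]\times\R^n$ which is controlled by $d$, and $F\in\F$ is fixed. By Lemma \ref{lem_composition}, the entries of $\phi$, $E$, $E^{-1}$, $\Gamma$ and $\Omega$ satisfy $[\,\cdot\,]\lesssim1$. For $k\in\mathbb Z$, we set $l=k-20$ and
$$
\mathcal L_k\psi=\Box\psi+2\,\Gamma_{<l}(\partial^\alpha\phi_{<l})\,\partial_\alpha\psi.
$$
Equation (\ref{eq_phi}), the symmetry of $\Gamma$ and Lemma \ref{lem_para} give
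\begin{equation}
\|\mathcal L_k\phi_k\|_N\lesssim d_k^2.\label{paradiff}
\end{equation}

\begin{prop}
\label{prop_linear}
There is a constant $\eta_0\gtrsim1$ such that, if $\eta\le\eta_0$, then
$$
\|\psi\|_S\lesssim\|\psi[0]\|_\HH+\|\mathcal L_k\psi\|_N
$$
for all $\R^L$-valued functions $\psi$ with frequency in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$.
\end{prop}
\begin{proof}
\emph{Step 1: The gauge.} Choose $j_0<l$ with $\sum_{j<j_0}d_j\le\eta$. We set $U_j=0$ for $j<j_0$ and define recursively
$$
B_j=\Omega_{<j-10}(\phi_j),\qquad V^j=I+\sum_{i<j}U_i,\qquad U_j=V^{j-10}B_j\quad(j\ge j_0).
$$
The subscripts of $B$ and $U$ do not denote projections. By induction, $U_j$ has frequency in $\{2^{j-2}\le|\xi|\le2^{j+2}\}$, and $V^j$ has frequency at most $2^{j+1}$. The matrix $B_j$ is antisymmetric, and $\|B_j\|_S\lesssim d_j$ by (\ref{SS1}).

We claim that $\|U_j\|_S\le C_*d_j$ and that $V^j$ has operator norm at most $2$ everywhere. Suppose that this holds for all smaller indices. If $C_*\eta\le1$, then $\|V^{j-10}\|_S\lesssim1$, and so $\|U_j\|_S\le Cd_j$ with a constant $C$ that does not depend on $C_*$. We take $C_*=C$. By antisymmetry, $U_i(V^{i-10})^T+V^{i-10}U_i^T=0$. Hence, for $i<j$,
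$$
V^{i+1}(V^{i+1})^T-V^i(V^i)^T=U_i(V^i-V^{i-10})^T+(V^i-V^{i-10})U_i^T+U_iU_i^T,
$$
which is $O(d_i^2)$ in $L^\infty$. Summation gives $\|V^j(V^j)^T-I\|_{L^\infty}\lesssim\eta^2$, and this closes the induction for small $\eta$. The same bound holds for $(V^j)^TV^j-I$, which has the same eigenvalues. By (\ref{algebra}),
\begin{equation}
[V^j]\lesssim1,\qquad\|(V^j)^TV^j-I\|_S\lesssim\eta.\label{orth}
\end{equation}
Our gauge is $W=V^lE_{<l}$. With $\widetilde W=(E^{-1})_{<l}(V^l)^T$, we have
$$
\widetilde WW-I=(E^{-1})_{<l}\big((V^l)^TV^l-I\big)E_{<l}+\big((E^{-1})_{<l}E_{<l}-(E^{-1}E)_{<l}\big).
$$
Therefore (\ref{algebra}), (\ref{orth}) and Lemma \ref{lem_negligible}(ii) imply that
\begin{equation}
\|W\|_S+\|\widetilde W\|_S\lesssim1,\qquad\|\widetilde WW-I\|_S\lesssim\eta.\label{inverse}
\end{equation}

\emph{Step 2: First derivatives of $W$.} For one-forms of frequency at most $2^{l+10}$, we write $a\equiv a'$ if the entries of the difference satisfy
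\begin{equation}
\|(a-a')^\alpha\,\partial_\alpha\varphi\|_N\lesssim\eta\|\varphi\|_S\label{equiv}
\end{equation}
for all scalar $\varphi$ with frequency in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. By (\ref{SN1}), this relation may be multiplied by functions $b$ of frequency at most $2^{l+10}$ with $\|b\|_S\lesssim1$. If $h$ and $g$ have frequencies comparable to $2^i$ and $2^j$, where $i,j\le l+3$, then (\ref{SN1}), (\ref{bi}) and (\ref{tri}) give
\begin{align}
\|b\,Q(g,\varphi)\|_N&\lesssim\|g\|_S\|\varphi\|_S,\label{basic1}\\
\|b\,h\,Q(g,\varphi)\|_N&\lesssim2^{-\delta(i-j)_+}\|h\|_S\|g\|_S\|\varphi\|_S.\label{basic2}
\end{align}
We use the second estimate together with
\begin{equation}
\sum_{j\le i+13}2^{-\delta(i-j)_+}d_id_j\lesssim\eta^2,\label{schur}
\end{equation}
where the sum is taken over both indices.

Applying $P_{<l}$ to (\ref{eq_E}) and using Lemma \ref{lem_negligible}, we obtain
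\begin{equation}
\partial E_{<l}\equiv E_{<l}\,\Gamma_{<l}(\partial\phi_{<l})-\Omega_{<l}(\partial\phi_{<l})\,E_{<l}.\label{dE}
\end{equation}
On the other hand, the definition of $V^l$ gives
\begin{align*}
\partial V^l-V^l\Omega_{<l}(\partial\phi_{<l})={}&-V^l\Omega_{<l}(\partial\phi_{<j_0})\\
&+\sum_{j_0\le j<l}\ \sum_{i<j-10}\Big(\partial U_i\,\Omega_{<j-10}(\phi_j)+V^{j-10}(\partial\Omega_i)(\phi_j)\Big)\\
&-\sum_{j_0\le j<l}\ \sum_{j-10\le i<l}\Big(U_i\,\Omega_{<l}(\partial\phi_j)+V^{j-10}\,\Omega_i(\partial\phi_j)\Big).
\end{align*}
The first term is $\equiv0$ by (\ref{basic1}) and the choice of $j_0$. Every entry of a summand in the two double sums is a finite sum of terms $b\,h\,\partial g$, in which the frequency of $g$ is at most a constant times that of $h$. These sums are thus $\equiv0$ by (\ref{basic2}) and (\ref{schur}). Combining this with (\ref{dE}), we see that the terms containing $\Omega$ cancel:
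\begin{equation}
\partial W\equiv W\,\Gamma_{<l}(\partial\phi_{<l}).\label{dW}
\end{equation}

\emph{Step 3: The term $\Box W$.} We use the norms $Z_j$ of Lemma \ref{lem_potential}. Its parts (ii) and (iii) give $\|\Box B_j\|_{Z_j}\lesssim\eta^2$. Let $z_j=\|\Box U_j\|_{Z_j}$. By part (i), we have $\|\Box V^{j'}\|_{Z_j}\lesssim\sup_{i<j}z_i$ for all $j'\le j$. Since $\|B_j\|_S\lesssim\eta$, part (ii) yields
$$
z_j\lesssim\eta\sup_{i<j}z_i+\eta^2.
$$
As $z_i=0$ for $i<j_0$, induction shows that $z_j\lesssim\eta^2$ if $\eta$ is small. Hence $\|\Box V^l\|_{Z_l}\lesssim\eta^2$. Applying (ii) and (iii) once more, we find $\|\Box W\|_{Z_l}\lesssim\eta^2$, and thus
\begin{equation}
\|(\Box W)\psi\|_N\lesssim\eta^2\|\psi\|_S.\label{boxW}
\end{equation}

\emph{Step 4: Conclusion.} The function $W\psi$ has frequency comparable to $2^k$, and
$$
\Box(W\psi)=W\mathcal L_k\psi+2\big(\partial^\alpha W-W\Gamma_{<l}(\partial^\alpha\phi_{<l})\big)\partial_\alpha\psi+(\Box W)\psi.
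$$
By (\ref{SN1}), (\ref{dW}) and (\ref{boxW}), its $N$-norm is at most $C\|\mathcal L_k\psi\|_N+C\eta\|\psi\|_S$. Bernstein's inequality and (\ref{energy}) give $\|\partial_tW\|_{L^\infty}\lesssim2^k$, so that $\|(W\psi)[0]\|_\HH\lesssim\|\psi[0]\|_\HH$. We now write $\psi=\widetilde W(W\psi)-(\widetilde WW-I)\psi$ and use (\ref{energy}), (\ref{SS1}) and (\ref{inverse}). The result is
$$
\|\psi\|_S\lesssim\|\psi[0]\|_\HH+\|\mathcal L_k\psi\|_N+\eta\|\psi\|_S.
$$
The left-hand side is finite by Proposition \ref{prop_spaces}(ii), so the last term can be absorbed.
\end{proof}

\subsection{Global regularity}
\begin{prop}
\label{prop_apriori}
There are constants $\varepsilon_0\gtrsim1$ and $\kappa\lesssim1$ such that every nonconstant classical wave map on $[0,T_1]\times\R^n$ with $\|u[0]\|_0\le\varepsilon_0$ is controlled by $\kappa c$, where $c$ is the envelope (\ref{envelope}).
\end{prop}
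\begin{proof}
Let
\begin{equation}
\beta(T)=\sup_{F\in\F}\,\sup_k\,c_k^{-1}\|P_kF(u)\|_{S[0,T]}.\label{beta}
\end{equation}
Suppose that $\beta(T)\le\kappa$ and that $\kappa\varepsilon_0$ is small. By (\ref{young}), Proposition \ref{prop_linear} then applies on $[0,T]$ with $d=\kappa c$. We apply it to $\psi=\phi_k$ and use (\ref{paradiff}) and Lemma \ref{lem_data}. Since $F(u)$ is a component of $\phi$, and since the constants do not depend on $F\in\F$, this gives
$$
\beta(T)\le C'(1+\kappa^2\varepsilon_0)
$$
with $C'$ independent of $\kappa$. Let $C''$ and $\tau$ be as in Lemma \ref{lem_step}. We set $\kappa=C''(2C'+1)$ and choose $\varepsilon_0$ so small that the above applies and $\kappa^2\varepsilon_0\le1$. Then $\beta(T)\le\kappa$ implies $\beta(T)\le2C'$, and hence $\beta(\min\{T+\tau,T_1\})\le\kappa$. As $\beta(\tau)\le\kappa$, we reach $T_1$ in finitely many steps.
\end{proof}

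We can now solve Problem \ref{problem_regularity}.

\begin{thm}
\label{thm_regularity}
Let $n\in\{2,3\}$ and let $\M$ be a complete Riemannian manifold of bounded geometry. There are constants $\varepsilon_0,C>0$, depending only on $n$, $m$, $r_0$ and finitely many of the $C_j$, with the following property. All classical data with $\|u[0]\|_0\le\varepsilon_0$ have a unique classical solution $u:\R^{1+n}\to\M$, and
\begin{equation}
\sup_{t\in\R}\|u[t]\|_s\le C\|u[0]\|_s\qquad\text{for }|s|\le\sigma/2.\label{bound}
\end{equation}
In particular, for $n=2$, all classical data of energy $\int|\partial_tu|^2+|\nabla_xu|^2\,dx\le\varepsilon_0^2$ have a global smooth solution.
\end{thm}
\begin{proof}
We may assume that the data are not constant. By time reversal, it suffices to consider the maximal forward solution, defined on $[0,T_*)$. Proposition \ref{prop_apriori}, Lemma \ref{lem_composition} and (\ref{energy}) give
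\begin{equation}
\|P_kH(u)[t]\|_\HH\lesssim\|H\|_{C^K}\,c_k\qquad\text{for }0\le t<T_*.\label{pointwise}
\end{equation}
Together with (\ref{young}), this proves (\ref{bound}) on $[0,T_*)$.

Suppose that $T_*<\infty$. We first show that $u$ has relatively compact image. By (\ref{pointwise}) and Bernstein's inequality, $\|P_kY(u)\|_{L^\infty}\lesssim c_k$. Since $c$ is summable, there is $\ell>0$ such that
$$
|Y(u(t,x))-Y(u(t,x'))|<1\qquad\text{for }|x-x'|\le\ell,\ t<T_*.
$$
Let $u(t,x)\in B(p_\lambda,r)$ with $\lambda\in\Lambda_\nu$. If the image of the segment from $x$ to $x'$ left $B(p_\lambda,2r)$, then $y_\nu=x_\lambda$ would have changed by at least one at the first exit. Therefore $u(t,x)$ and $u(t,x')$ have distance at most $3r$. As $u=p$ for $|x|\ge R+T_*$, a chain of such segments shows that the image of $u$ is bounded. By completeness, it lies in a compact set $\mathcal K$.

We regard a neighbourhood of $\mathcal K$ as a subset of a closed manifold, which we embed isometrically into a Euclidean space. Near $\mathcal K$, each component of this embedding agrees with a function $H\in C^\infty_c(\M)$. By (\ref{pointwise}), the embedded solution is bounded in $\HH^{\sigma/2}$. It is also bounded and equal to a constant outside a fixed ball. Proposition \ref{prop_local} therefore extends it beyond $T_*$. For a short time, the extension stays in the chosen neighbourhood of $\mathcal K$, and so it is a wave map into $\M$. This contradicts the maximality of $T_*$.
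\end{proof}

\begin{remark}
For $n=2$, it is enough that some Riemannian covering of $\M$ has bounded geometry, since classical data lift to classical data of the same energy. Even for closed targets, the theorem contains a statement which does not follow from the embedded case: the threshold is independent of the diameter and the topology. We make no claim about targets all of whose coverings have injectivity radius zero.
\end{remark}

\subsection{Stability}
The same linear estimate solves Problem \ref{problem_stability}. No path of data joining the two solutions is needed.

\begin{thm}
\label{thm_stability}
If $\varepsilon_0$ is small enough, then any two solutions $u,v$ from Theorem \ref{thm_regularity} with the same value at infinity satisfy
\begin{equation}
\sup_{t\in\R}\rho_w(u[t],v[t])\le C\rho_w(u[0],v[0]).\label{weak}
\end{equation}
Moreover, let $u^i$ be such solutions, and suppose that their data form a Cauchy sequence for $\rho=\rho_0+\rho_w$. Then $\sup_t\rho(u^i[t],u^{i'}[t])\to0$ as $i,i'\to\infty$. Hence the flow extends continuously, and uniformly in time, to the $\rho$-completion of the set of small classical data.
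\end{thm}
\begin{proof}
We work on $[0,T]$. Both maps are controlled by $d=\kappa(c+c')$, where $c$ and $c'$ are the envelopes of their data, and $\eta\lesssim\varepsilon_0$. The number $\mu$ in Lemma \ref{lem_composition} is finite by Proposition \ref{prop_spaces}(ii), because the functions $F(u)-F(v)$, $F\in\F$, are bounded in $C^\infty$ and supported in a fixed compact set.

Fix $F\in\F$. Let $\phi'$ and $\Gamma'$ denote the quantities belonging to $v$, and set $\psi=\phi-\phi'$. Then $\{\psi\}+\{\Gamma-\Gamma'\}\lesssim\mu$ and $[\psi]\lesssim1$. From (\ref{eq_phi}) we obtain
$$
\Box\psi+2\Gamma(\partial^\alpha\phi)\partial_\alpha\psi=\Gamma(\partial^\alpha\psi)\partial_\alpha\psi-(\Gamma-\Gamma')(\partial^\alpha\phi')\partial_\alpha\phi'.
$$
We apply Lemma \ref{lem_para} to the three nonlinear terms. In each of them, one factor $\psi$ or $\Gamma-\Gamma'$ is measured by the envelope $\mu2^{\sigma j}$, and the other factors are measured by $d$. The remainders are $O(\eta\mu2^{\sigma k})$ in $N$. One of the main terms is the first order part of $\mathcal L_k\psi_k$. The others have one of the forms
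$$
f_{<l}\,Q(\psi_{<l},h_k)\qquad\text{or}\qquad(\Gamma-\Gamma')_{<l}\,Q(g_{<l},h_k),
$$
where we suppress components and $[f],[g],[h]\lesssim1$. By (\ref{basic1}) and (\ref{basic2}), their $N$-norms are bounded by constant multiples of
$$
\sum_{j<l}\mu2^{\sigma j}d_k\lesssim\eta\mu2^{\sigma k}\qquad\text{and}\qquad\sum_{i,j<l}2^{-\delta(i-j)_+}\mu2^{\sigma i}d_jd_k\lesssim\eta^2\mu\sum_{i<l}(l-i)2^{\sigma i}\lesssim\eta^2\mu2^{\sigma k},
$$
respectively. Proposition \ref{prop_linear} now gives $\{\psi\}\lesssim\rho_w(u[0],v[0])+\eta\mu$. Taking the supremum over $F$ and absorbing the last term, we get $\mu\lesssim\rho_w(u[0],v[0])$. Then (\ref{weak}) follows from Lemma \ref{lem_composition} and (\ref{energy}).

For the second claim, note that $\|c^i-c^{i'}\|_{\ell^2}\lesssim\rho_0(u^i[0],u^{i'}[0])$ by (\ref{envelope}). The envelopes $c^i$ thus converge in $\ell^2$. For every $k_1$, estimates (\ref{pointwise}) and (\ref{weak}) give
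$$
\sup_t\rho_0(u^i[t],u^{i'}[t])^2\lesssim\sum_{|k|>k_1}(c^i_k+c^{i'}_k)^2+2^{2\sigma k_1}\rho_w(u^i[0],u^{i'}[0])^2.
$$
We first let $i,i'\to\infty$ and then $k_1\to\infty$.
\end{proof}

\section*{Appendix}
\begin{lem}
\label{lem_para}
Let $\|f_j\|_S\le\alpha_j$, $\|g_j\|_S\le\beta_j$ and $\|h_j\|_S\le\gamma_j$ with envelopes $\alpha,\beta,\gamma$, and let $l=k-20$. Then
$$
\|P_k(fg)\|_S\lesssim\|f_{<l}\|_S\,\beta_k+\alpha_k\|g_{<l}\|_S+\alpha_k\beta_k
$$
and
$$
\|P_k(fQ(g,h))-f_{<l}Q(g_{<l},h_k)-f_{<l}Q(g_k,h_{<l})\|_N\lesssim(\|f_{<l}\|_S+\alpha_k)\beta_k\gamma_k.
$$
\end{lem}
\begin{proof}
We have $P_k(f_{<l}g_{<l})=0$. In $P_k(f_{<l}g_{\ge l})$, only the $g_j$ with $|j-k|\le2$ contribute, and (\ref{SS1}) applies. The same holds with $f$ and $g$ interchanged. For $k_1,k_2\ge l$, we have
\begin{equation*}
2^{-\delta(k_*-k)}\lesssim2^{-\delta|k_1-k|/2}\,2^{-\delta|k_2-k|/2}.\tag{$*$}
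\end{equation*}
So $\|P_k(f_{\ge l}g_{\ge l})\|_S\lesssim\alpha_k\beta_k$ by (\ref{SS2}). This proves the first estimate.

For the second one, we begin with $f_{\ge l}$. If $k_1\ge l$, then each of the three indices satisfies
$$
|k_i-k|\le(k_*-k)+(k_1-\min\{k_2,k_3\})_++O(1).
$$
The factor in (\ref{tri}) is therefore at most $C\prod_i2^{-\delta|k_i-k|/3}$, and these terms sum to $O(\alpha_k\beta_k\gamma_k)$. Next, $P_k(f_{<l}Q(g_{<l},h_{<l}))=0$, and
$$
\|P_k(f_{<l}Q(g_{\ge l},h_{\ge l}))\|_N\lesssim\|f_{<l}\|_S\,\beta_k\gamma_k
$$
by (\ref{SN1}), (\ref{bi}) and $(*)$. By symmetry, it remains to consider $P_k(a^\alpha\partial_\alpha h_{\ge l})$ with $a^\alpha=f_{<l}\,\partial^\alpha g_{<l}$. Here $h_{\ge l}$ may be replaced by $\tilde h=\sum_{|j-k|\le2}h_j$, and $P_k\tilde h=h_k$. If $\varrho_k$ is the kernel of $P_k$, then
$$
\big(P_k(a^\alpha\partial_\alpha\tilde h)-a^\alpha\partial_\alpha h_k\big)(x)=-\int_0^1\!\!\int\varrho_k(z)\,z\cdot\nabla_xa^\alpha(x-\vartheta z)\,\partial_\alpha\tilde h(x-z)\,dz\,d\vartheta,
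$$
and $\int|z||\varrho_k(z)|\,dz\lesssim2^{-k}$. If $\nabla_x$ falls on $g$, then (\ref{SN1}) and (\ref{bi}) give the bound
$$
\|f_{<l}\|_S\sum_{j<l}2^{j-k}\beta_j\gamma_k\lesssim\|f_{<l}\|_S\,\beta_k\gamma_k.
$$
If it falls on $f$, then (\ref{tri}) gives the bound
$$
\sum_{i,j<l}2^{i-k}2^{-\delta(i-j)_+}\alpha_i\beta_j\gamma_k\le\sum_{i,j<l}2^{-\delta(k-i)/2}2^{-\delta(k-j)/2}\alpha_i\beta_j\gamma_k\lesssim\alpha_k\beta_k\gamma_k.\qedhere
$$
\end{proof}

\begin{lem}
\label{lem_negligible}
Let $[f],[f'],[g]\lesssim1$, let $l=k-20$, and let $\equiv$ be defined by (\ref{equiv}). Then
\begin{enumerate}
\item[(i)] $P_{<l}(f\,\partial g)\equiv f_{<l}\,\partial g_{<l}$.
\item[(ii)] The function $q=(ff')_{<l}-f_{<l}f'_{<l}$ satisfies $\|q\|_S\lesssim\eta$ and $q\,\partial g_{<l}\equiv0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The difference of the two sides is
$$
\sum_{i\ge l-10}P_{<l}(f_i\,\partial g)-\sum_{l-10\le i<l}f_i\,\partial g_{<l}+\big(P_{<l}(f_{<l-10}\,\partial g)-f_{<l-10}\,\partial g_{<l}\big).
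$$
In the two sums, only the $g_j$ with $j\le i+13$ contribute. The function $P_{<l}(f_i\partial^\alpha g_j)\partial_\alpha\varphi$ has frequency comparable to $2^k$ and is an average of expressions as in (\ref{tri}). Its $N$-norm is thus at most $C2^{-\delta(i-j)_+}d_id_j\|\varphi\|_S$. The same bound holds for the terms of the second sum, and (\ref{schur}) applies. In the bracket, the contribution of $g_j$ vanishes unless $|j-l|\le3$. The remaining terms are $\equiv0$ by (\ref{basic1}), since $d_j\le\eta$.

(ii) The function $q$ vanishes at spatial infinity, and $q_i=0$ for $i>l+2$. For $i\ge l-10$, we have $\|q_i\|_S\lesssim d_i\le\eta$ by (\ref{algebra}). For $i<l-10$, we have $q_i=P_i(ff'-f_{<l}f'_{<l})$. This contains only products $f_jf'_{j'}$ with $j,j'\ge l-3$ and $|j-j'|\le3$, to which we apply (\ref{SS2}). In all cases,
$$
\|q_i\|_S\lesssim2^{-\delta(l-i)}\eta.
$$
Summation gives $\|q\|_S\lesssim\eta$. Finally, (\ref{basic2}) shows that
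$$
\|q\,Q(g_{<l},\varphi)\|_N\lesssim\eta^2\|\varphi\|_S\sum_{i\le l+2}2^{-\delta(l-i)}\sum_{j<l}2^{-\delta(i-j)_+}\lesssim\eta^2\|\varphi\|_S.\qedhere
$$
\end{proof}

\begin{lem}
\label{lem_potential}
For functions $R$ of frequency at most $2^{j+4}$, let
$$
\|R\|_{Z_j}=\sup_{k\ge j+10}\ \sup_\varphi\ 2^{\delta(k-j)}\frac{\|R\varphi\|_N}{\|\varphi\|_S},
$$
where $\varphi\neq0$ has frequency in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. Then the following holds.
\begin{enumerate}
\item[(i)] If $i\le j$ and $R$ has frequency at most $2^{i+4}$, then $\|R\|_{Z_j}\le2^{-\delta(j-i)}\|R\|_{Z_i}$.
\item[(ii)] If $[g],[h]\lesssim1$ and both functions have frequency at most $2^{j+2}$, then
$$
\|\Box(gh)\|_{Z_j}\lesssim\|g\|_S\|\Box h\|_{Z_j}+\|h\|_S\|\Box g\|_{Z_j}+\eta^2.
$$
\item[(iii)] If $u$ is a wave map controlled by $d$ and $h=H(u)$ with $H$ uniformly smooth, then $\|\Box h_j\|_{Z_j}+\|\Box h_{<j'}\|_{Z_j}\lesssim\eta^2$ for all $j'\le j$.
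\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is immediate from the definition. By (\ref{SN1}), we have $\|bR\|_{Z_j}\lesssim\|b\|_S\|R\|_{Z_j}$ if $b$ and $R$ have frequency at most $2^{j+3}$. For $g,h$ as in (ii), we apply (\ref{tri}) with $\varphi$ as the undifferentiated factor. This gives
$$
\|Q(g,h)\|_{Z_j}\lesssim\sum_{i,i'\le j+3}2^{-\delta(j-\min\{i,i'\})}d_id_{i'}\lesssim\eta^2.
$$
Part (ii) now follows from $\Box(gh)=g\Box h+h\Box g+2Q(g,h)$.

For (iii), we apply Lemma \ref{lem_para} to (\ref{eq_H}). The coefficients satisfy $[H_{bc}(u)]\lesssim1$ by Lemma \ref{lem_composition}. Thus $\Box h_j$ is a finite sum of terms $f_{<j-20}Q(\phi^b_{<j-20},\phi^c_j)$ with $[f]\lesssim1$ and of a remainder $R$. The former are $O(\eta^2)$ in $Z_j$ by the two estimates just proved. The remainder has frequency comparable to $2^j$, so that (\ref{SN2}) gives $\|R\|_{Z_j}\lesssim\|R\|_N\lesssim d_j^2$. The bound for $\Box h_{<j'}=\sum_{i<j'}\Box h_i$ follows from (i).
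\end{proof}

\begin{lem}
\label{lem_step}
Let $u$ be a nonconstant classical wave map on $[0,T_1]\times\R^n$ with $\|u[0]\|_0\le1$, and let $\beta$ be defined by (\ref{beta}). There are a constant $C''\lesssim1$ and a number $\tau\in(0,T_1]$, depending on $u$, such that
$$
\beta(\tau)\le C'',\qquad\beta(T')\le C''(\beta(T)+1)\quad\text{for }0<T<T'\le\min\{T+\tau,T_1\}.
$$
\end{lem}
\begin{proof}
Let $f=P_kF(u)$ with $F\in\F$. The functions $\Box F(u)$ are bounded in $C^\infty$ and supported in a fixed compact set. Hence
$$
\|\Box f(t)\|_{\dot H^{n/2-1}}+\|\partial_t\Box f(t)\|_{\dot H^{n/2-1}}\le C_u2^{-|k|},
$$
where $C_u$ does not depend on $F$ or $k$. By Proposition \ref{prop_spaces}(ii) and Lemma \ref{lem_data},
$$
\|f\|_{S[0,T]}\lesssim c_k+TC_u2^{-|k|}.
$$
Since $c_k\ge c_02^{-\sigma|k|}$, this proves the first claim for small $\tau$. It also gives $k_1\geq 0$ such that $\|f\|_{S[0,T_1]}\lesssim c_k$ for $|k|>k_1$.

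Now let $|k|\le k_1$ and $\tau\le2^{-k_1}$. Let $\tilde f$ be an extension of $f|_{[0,T]}$ to $\R^{1+n}$ with frequency comparable to $2^k$ and $\|\tilde f\|_S\lesssim\beta(T)c_k$. Let $g$ be its convolution in time with a mollifier supported in $[-\tau,\tau]$. Then $\|g\|_S\le\|\tilde f\|_S$, and by (\ref{energy}),
$$
\|\Box g(t)\|_{\dot H^{n/2-1}}\lesssim(\tau^{-1}+2^k)\|\tilde f\|_S\lesssim\tau^{-1}\beta(T)c_k.
$$
For $t\in[\tau,T-\tau]$, the function $g$ is the mollification of $f$, and so $\|\Box(f-g)(t)\|_{\dot H^{n/2-1}}\le C_u\tau$. The rest of $[0,T']$ has length at most $3\tau$. Applying (\ref{energy}) to $f-g$, we obtain
$$
\|f\|_{S[0,T']}\lesssim(1+\beta(T))c_k+C_u(1+T_1)\tau.
$$
It remains to choose $\tau$ so small that the last term is at most $\min_{|k|\le k_1}c_k$.
\end{proof}

\end{document}
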